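\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assump}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\rvA}{\mathsf{A}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\barw}{\bar{w}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\gap}{\mathrm{gap}}
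\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{A Sketched Multiplicative Gradient Method and the Matrix-Vector Complexity of Packing and Covering Semidefinite Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the number of matrix-vector products needed to solve packing and covering semidefinite programs to relative accuracy $\eps$. For each of the two programs the answer is $\eps^{-5/2}$. Our method runs in time $\tO(N/\eps^{5/2})$ on inputs of size $N$, independently of the scaling of the data. The best bound that we know how to obtain from earlier methods is $\tO(N/\eps^{9/2})$. The method is a randomized relative of the generalized multiplicative gradient method: it adds one Gaussian rank-one matrix per iteration and never diagonalizes a matrix. It applies to a class of logarithmically homogeneous problems over the spectraplex. In particular, it solves maximum-likelihood quantum state tomography in the nearly linear time $\tO(N/\eps^{3/2})$. Our lower bounds hold for all adaptive randomized algorithms. They match the upper bounds for the whole scale of power-mean objectives between tomography and covering.
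\end{abstract}

\section{Introduction}\label{sec:intro}

Our starting point is the following pair of semidefinite programs (SDPs), whose data are nonzero real symmetric positive semidefinite (PSD) matrices $A_1,\ldots,A_m$ of order $n$:
\begin{align}
\OPT&:=\max\big\{\textstyle\sum_{j=1}^m y_j:\ y\ge0,\ \sum_{j=1}^m y_jA_j\preceq I\big\},\tag{PACK}\label{eq:PACK}\\
\OPT&\phantom{:}=\min\big\{\tr X:\ X\succeq0,\ \ip{A_j}{X}\ge1\ \ \forall\,j\in[m]\big\}.\tag{COV}\label{eq:COV}
\end{align}
The two programs are dual to each other, and together they are called a positive SDP. A feasible point of either one is \emph{$\eps$-optimal} if its value is within a factor $e^{\eps}$ of $\OPT$. Positive SDPs go back to the work of Klein and Lu~\cite{KL} on cuts and colorings.

Since the $A_j$ may be scaled arbitrarily, general-purpose first-order methods (FOMs) pay a data-dependent ``width'' factor on these problems. Jain and Yao~\cite{JY} removed this factor with a method that takes $\tO(\eps^{-13})$ iterations. Allen-Zhu, Lee and Orecchia~\cite{ALO} and Peng, Tangwongsan and Zhang~\cite{PTZ} reduced the count to $\tO(\eps^{-3})$, and it is noted in~\cite{ALO} that $\tO(\eps^{-2})$ is possible (see also~\cite{JLT}). Each iteration of these methods estimates numbers of the form $\ip{A_j}{\exp\Theta}$ to relative accuracy $\eps$. This takes $\tO(\eps^{-2})$ random vectors, and at best $\tO(\eps^{-1/2})$ matrix-vector products for each of them. On inputs of size $N$, the resulting time is $\tO(N/\eps^{9/2})$. For positive \emph{linear} programs, Diakonikolas and Kornowski~\cite{DK} recently obtained the time $\tO(N/\eps)$ and a nearly tight oracle lower bound. To our knowledge, the right exponent for positive SDPs has been open.

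A second problem with the same data is maximum-likelihood quantum state tomography. Given a positive probability vector $p$ and the spectraplex $\calS_n:=\{X\succeq0:\tr X=1\}$, it reads
\begin{equation}
{\max}_{X\in\calS_n}\ \big\{F(X):=\textstyle\sum_{j=1}^m p_j\ln\ip{A_j}{X}\big\}.\tag{QST}\label{eq:QST}
\end{equation}
Lin, Cheng and Li~\cite{LCL} proved the rate $O(\ln(n)/t)$ for the iteration
\begin{equation}
X_{t+1}\ \propto\ \exp\big(\ln X_t+\ln\nabla F(X_t)\big).\label{eq:GMG}
\end{equation}
Zhao~\cite{Zhao} developed this iteration into the generalized multiplicative gradient (GMG) method, which has the same rate on a class of logarithmically homogeneous problems over symmetric cones. (See Chu and Li~\cite{CL} for a recent mirror-descent view on the simplex.) The iteration count of GMG is nearly free of the dimension, but its total cost is not, because~\eqref{eq:GMG} takes the logarithm and the exponential of dense matrices. In tomography $n$ is exponential in the number of qubits, so this is a serious limitation.

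These observations lead to one question for all three problems. If the data may only be multiplied with vectors, what is the least total cost of an $\eps$-optimal solution? We answer it up to logarithmic factors.

\subsection{Problem Class}

Let $\rvA X:=(\ip{A_j}{X})_{j=1}^m$, with adjoint $\rvA^*w=\sum_jw_jA_j$. Let $f:\bbR^m_{++}\to\bbR$ be concave and differentiable, with $\nabla f>0$ and
\[
f(ts)=f(s)+\ln t,\qquad\forall\,s>0,\ \ \forall\,t>0.
\]
We call such a function logarithmically homogeneous (LH). We study the problem
\begin{equation}
F^*:=\sup\big\{F(X):=f(\rvA X):\ X\in\calS_n,\ \rvA X>0\big\}.\tag{P}\label{eq:P}
\end{equation}
A feasible $X$ is $\eps$-optimal for~\eqref{eq:P} if $F(X)\ge F^*-\eps$. The dual of~\eqref{eq:P} is to minimize
\[
D(w):={\sup}_{s>0}\ \{f(s)-\ln\ip{w}{s}\}\qquad\text{subject to}\quad w>0,\quad\rvA^*w\preceq I.
\]
One further condition on $f$ will be introduced in Assumption~\ref{assump:mono}.

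Our main examples are the \emph{power means}. For a positive probability vector $p$ and $1<\kappa<\infty$, let
\begin{equation}
f_\kappa(s):=\frac{1}{1-\kappa}\ln\sum_{j}p_js_j^{1-\kappa},\qquad f_1(s):=\sum_jp_j\ln s_j,\qquad f_\infty(s):=\ln\min_js_j.\label{eq:power}
\end{equation}
The choice $f=f_1$ gives~\eqref{eq:QST}. The nonsmooth limit $f=f_\infty$ gives a rescaled form of~\eqref{eq:COV}, with $F^*=-\ln\OPT$.

Complex Hermitian data need no separate treatment. Identifying $\mathbb{C}^n$ with $\bbR^{2n}$ turns each form $v^*A_jv$ into a real PSD form, and it does not change the convex hull of the vectors $(v^*A_jv)_j$ with $\|v\|=1$. Conversely, for real data a complex product amounts to two real ones, and the real part of a solution is a solution.

\subsection{Computational Model}

A \emph{query} submits a vector $v\in\bbR^n$ and returns $A_1v,\ldots,A_mv$. In our lower bounds, an algorithm may choose its queries adaptively and at random, do unlimited computation between them, and return a matrix of any rank.

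Our method uses only two consequences of a query, namely $(\rvA^*w)v$ and $\rvA(vv^\top)$. Let $N$ be $m+n$ plus the total number of nonzero entries of the $A_j$, or of given factors $Q_j$ with $A_j=Q_jQ_j^\top$. Then both cost $O(N)$ operations. We count operations in exact real arithmetic, with elementary functions and Gaussian samples at unit cost.

\subsection{Main Contributions}

We propose the sketched multiplicative gradient (SMG) method (Algorithm~\ref{algo:SMG}). Under a monotonicity assumption with a parameter $\kappa\ge1$, it solves~\eqref{eq:P} and its dual with $\tO(\kappa\eps^{-3/2})$ queries (Theorem~\ref{thm:rate}). It therefore solves~\eqref{eq:PACK} and~\eqref{eq:COV} in time $\tO(N/\eps^{5/2})$, and~\eqref{eq:QST} in time $\tO(N/\eps^{3/2})$ (Section~\ref{sec:function}).

We then prove that these query counts are optimal up to logarithmic factors. Every algorithm needs $\Omega(\eps^{-5/2})$ queries for~\eqref{eq:PACK} (Theorem~\ref{thm:lb_pack}). For the power mean $f_\kappa$ with any $\kappa\in[1,\infty]$, every algorithm needs
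\[
\Omega\big(\min\{\kappa,1/\eps\}\cdot\eps^{-3/2}\big)
\]
queries (Theorem~\ref{thm:lb_power}). This gives $\Omega(\eps^{-5/2})$ for~\eqref{eq:COV} and $\Omega(\eps^{-3/2})$ for~\eqref{eq:QST}.

The main obstacle to the upper bound is the lack of a variance bound. One Gaussian vector estimates the numbers $\ip{A_j}{\exp\Theta}$ only up to constant factors, and these numbers can be far larger than their running averages. We do not bound the variance at all. By monotonicity, the error that a sample causes in the gradient has a definite sign. If the newest gradient is overweighted by a logarithmic factor, this error is paid for by a decrease of the potential function.

Several ingredients come from earlier work. Gaussian sketches of matrix exponentials were used by Arora and Kale~\cite{AK}, and low-rank versions appear in~\cite{AL,CDST}. Rank-one Frank--Wolfe updates over the spectraplex are due to Hazan~\cite{Hazan}. Viewing such updates as a game, and counting the newest gradient again, are familiar from~\cite{AW,RS}. Our use of the two sequences $x_t$ and $z_t$ in the analysis resembles linear coupling~\cite{AO}, and the value of sign-consistent updates for positive SDPs was recognized in~\cite{ALO}. The lower bounds use the Gaussian conditioning technique of~\cite{SER,BHSW}.

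\subsection{Notations}

Inequalities between vectors are entrywise. For $X$ in the space $\bbS^n$ of symmetric matrices, $\lambda_1(X)\ge\cdots\ge\lambda_n(X)$ are its eigenvalues and $\lambda_{\max}:=\lambda_1$. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $a_+:=\max\{a,0\}$. The notation $\tO$ hides factors polynomial in $\ln(2mn/\eps)$ and, where they occur, in $\ln\kappa$ and $\ln(1/\min_jp_j)$.

\section{Background on Matrix Functions and Gaussian Matrices}\label{sec:background}

The lemmas of this section are known or routine. Their derivations are in Appendix~\ref{app:background}.

\medskip\noindent{\bf Matrix exponentials.} The function $\Theta\mapsto\tr\exp\Theta$ is convex on $\bbS^n$, with gradient $\exp\Theta$.

\begin{lemma}\label{lem:GT}
If $\Theta\in\bbS^n$ and $0\preceq E\preceq I$, then $\tr\exp(\Theta-E)\le\tr\exp\Theta-\frac12\ip{\exp\Theta}{E}$.
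\end{lemma}

\begin{lemma}\label{lem:poly}
For $\beta\ge\ell\ge1$, there is a polynomial $\pi$ of degree $O(\sqrt{\beta\ell})$ such that $|\pi(\theta)^2-e^\theta|\le e^{-\ell}$ for all $\theta\in[-\beta,\ell]$.
\end{lemma}

\noindent{\bf Random vectors.}

\begin{lemma}\label{lem:tail}
If $v\sim\mathcal N(0,\Sigma)$, $A\succeq0$ and $K\ge0$, then $\bbE\,(v^\top Av-K\ip{A}{\Sigma})_+\le3e^{-K/4}\ip{A}{\Sigma}$.
\end{lemma}

\noindent For $u$ uniform on the unit sphere of $\bbR^n$ and $M\in\bbS^n$, we use the following standard facts.
\begin{enumerate}[label=(S\arabic*),itemsep=1pt]
\item\label{S1} $\bbP(u_1^2\le a^2/n)\le a$ for $a>0$.
\item\label{S2} $u^\top Mu$ has mean $\tr(M)/n$ and variance at most $2\|M\|_F^2/n^2$.
\item\label{S3} $\bbP(\|Mu\|>\|M\|_F/\sqrt n+a)\le2\exp(-c_0na^2/\|M\|^2)$ for $a>0$, where $c_0>0$ is an absolute constant~\cite[Theorem~5.1.4]{Ver}.
\item\label{S4} If $M$ is an orthogonal projector of rank $k$ and $0<a<1$, then $\bbP(nu^\top Mu\le(1-a)k)\le e^{-ka^2/4}$~\cite[Lemma~2.2]{DG}.
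\end{enumerate}

\noindent{\bf The Gaussian orthogonal ensemble.} We write $W\sim\mathrm{GOE}(n)$ if $W\in\bbS^n$ has independent centered Gaussian entries on and above the diagonal, of variance $2/n$ on the diagonal and $1/n$ off it. Given its eigenvalues, the eigenvectors of $W$ may be taken Haar distributed.

\begin{lemma}[Rigidity]\label{lem:rigid}
With probability tending to one as $n\to\infty$, we have $\lambda_n(W)\ge-3$ and
\[
(i/n)^{2/3}-n^{-1/2}\ \le\ 2-\lambda_i(W)\ \le\ 7(i/n)^{2/3}+n^{-1/2},\qquad\forall\,i\in[n].
\]
\end{lemma}

\begin{lemma}[Conditioning]\label{lem:cond}
Let $v_1,\ldots,v_T$ be orthonormal, where $T<n$ and $v_t$ is a function of the answers $Wv_1,\ldots,Wv_{t-1}$. Put $\Pi_t:=I-\sum_{k\le t}v_kv_k^\top$, $\xi_t:=\Pi_tWv_t$ and $\zeta_t:=v_t^\top Wv_t$. Then
\begin{equation}
W=\textstyle\sum_{t=1}^T\big(\xi_tv_t^\top+v_t\xi_t^\top+\zeta_tv_tv_t^\top\big)+\Pi_TW\Pi_T.\label{eq:decomp}
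\end{equation}
Given the first $t-1$ answers, $\xi_t\sim\mathcal N(0,\Pi_t/n)$ and $\zeta_t\sim\mathcal N(0,2/n)$. Given all $T$ answers, $\Pi_TW\Pi_T$ is distributed as $\Pi_TW'\Pi_T$ for an independent $W'\sim\mathrm{GOE}(n)$.
\end{lemma}

\section{Some Convex Analytic Properties of LH Functions}\label{sec:LH}

For $w>0$, let $\Lambda(w):=\lambda_{\max}(\rvA^*w)$. Part~(i) of the next lemma is the curvature bound of~\cite[Theorem~3.1]{Zhao}, and part~(ii) is weak duality.

\begin{lemma}\label{lem:LH}
\emph{(i)} For $s,s'>0$, we have $\ip{\nabla f(s)}{s}=1$ and $f(s')\le f(s)+\ln\ip{\nabla f(s)}{s'}$. Hence $F^*\le F(X)+\ln\lambda_{\max}(\nabla F(X))$ for every feasible $X$.
\emph{(ii)} For $w>0$, we have $F^*\le D(w)+\ln\Lambda(w)$.
\end{lemma}

\begin{proof}
Differentiating $f(ts)=f(s)+\ln t$ at $t=1$ gives the identity. By concavity, $f(s')+\ln t\le f(s)+t\ip{\nabla f(s)}{s'}-1$, and we take $t=1/\ip{\nabla f(s)}{s'}$. For~(ii), note that $f(\rvA X)\le D(w)+\ln\ip{\rvA^*w}{X}$.
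\end{proof}

Our method does not normalize its iterates, so we move the trace constraint into the objective. Fix $\kappa\ge1$ and define
\begin{equation}
h(z):=\int_0^ze^{(1-\kappa)u}\,\mathrm du,\qquad\psi:=h\circ f,\qquad\omega(s):=\nabla\psi(s)=e^{(1-\kappa)f(s)}\nabla f(s).\label{eq:omega}
\end{equation}
Since $h$ is concave and increasing, $\psi$ is concave. Also $\omega(ts)=t^{-\kappa}\omega(s)$. The function $\psi^\circ(w):=\sup_{s>0}\{\psi(s)-\ip{w}{s}\}$ is convex, and
\begin{equation}
\psi^\circ(\omega(s))=\psi(s)-\ip{\omega(s)}{s}.\label{eq:conj}
\end{equation}
For $w>0$ and $Z\succeq0$ with $\rvA Z>0$, define
\begin{align*}
\Gamma(Z,w)&:=\psi^\circ(w)-\psi(\rvA Z)+\tr Z,\\
\Delta(w)&:=D(w)+\ln\max\{\Lambda(w),1\}-F^*,\\
\gap(Z,w)&:=\big(F^*-F(Z/\tr Z)\big)+\big(1-e^{-\Delta(w)}\big).
\end{align*}
By Lemma~\ref{lem:LH}(ii), $\Delta(w)\ge0$, so both terms of $\gap(Z,w)$ are nonnegative.

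\begin{prop}\label{prop:gap}
Let $\tau:=e^{(1/\kappa-1)F^*}$. Then $\Gamma(Z,w)\ge\tau\,\gap(Z,w)-\tau(\Lambda(w)-1)_+$.
\end{prop}

\begin{proof}
Let $z^*:=F^*+\ln\tau=F^*/\kappa$, so that $h'(z^*)=\tau$. Put $t:=\tr Z$. By the concavity of $h$ and the inequality $\tau\ln(t/\tau)\le t-\tau$,
\[
\psi(\rvA Z)-t=h\big(F(Z/t)+\ln t\big)-t\le h(z^*)-\tau-\tau\big(F^*-F(Z/t)\big).
\]
Next, every ray in $\bbR^m_{++}$ contains a point $s$ with $f(s)=z^*$. The infimum of $\ip{w}{s}$ over these points is $e^{z^*-D(w)}=\tau\max\{\Lambda(w),1\}e^{-\Delta(w)}$. Since $\Delta(w)\ge0$, we get
\[
\psi^\circ(w)\ge h(z^*)-\tau e^{-\Delta(w)}-\tau(\Lambda(w)-1)_+.
\]
Subtracting the first inequality from the second proves the claim.
\end{proof}

\section{The SMG Method}\label{sec:algo}

\subsection{An Additional Assumption and Its Implications}

\begin{assump}\label{assump:mono}
For some known $\kappa\ge1$, the map $\omega$ in~\eqref{eq:omega} is order-reversing: if $s'\ge s>0$, then $\omega(s')\le\omega(s)$.
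\end{assump}

Adding a constant to $f$ preserves this assumption and the duality gap $D(w)-F(X)$. The assumption is used only through the next proposition. It says that along any averaging process the gradient grows slowly, and that it is dominated by its own running average.

\begin{prop}\label{prop:mono}
Let $\eta\in(0,1)$ and $r:=(1-\eta)^{-\kappa}$, and let $s_t>0$ satisfy $s_{t+1}\ge(1-\eta)s_t$. Put $w_t:=\omega(s_t)$, $\barw_0:=w_0$ and $\barw_{t+1}:=(1-\eta)\barw_t+\eta w_{t+1}$. Under Assumption~\ref{assump:mono},
\[
w_{t+1}\le rw_t\qquad\text{and}\qquad w_t\le(1+\kappa)\barw_t,\qquad\forall\,t\ge0.
\]
\end{prop}

\begin{proof}
We have $w_{t+1}\le\omega((1-\eta)s_t)=rw_t$. The second bound holds at $t=0$. If it holds at $t$, then
\[
(1+\kappa)\barw_{t+1}\ge(1-\eta)w_t+(1+\kappa)\eta w_{t+1}\ge\big[(1-\eta)^{1+\kappa}+(1+\kappa)\eta\big]w_{t+1}\ge w_{t+1}.\qedhere
\]
\end{proof}

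The method takes as input a feasible $X_0$ and a number $R\ge\lambda_{\max}(\nabla F(X_0))$. Note that $R\ge\ip{\nabla F(X_0)}{X_0}=1$. For $X_0=I/n$ we may take $R=n$, but this start needs the traces of the $A_j$. The following start needs only one query.

\begin{prop}\label{prop:start}
Let $X_0=uu^\top$, where $u$ is uniform on the unit sphere. With probability at least $0.99$, $X_0$ is feasible and $\lambda_{\max}(\nabla F(X_0))\le R:=10^4nm^2$.
\end{prop}

\begin{proof}
Apply~\ref{S1} with $a=1/(100m)$ along a top eigenvector of each $A_j$. With probability at least $0.99$, the vector $s:=\rvA X_0$ satisfies $s_j\ge\|A_j\|/R$ for all $j$. In that case $\lambda_{\max}(\nabla F(X_0))\le\sum_j\nabla_jf(s)\|A_j\|\le R\ip{\nabla f(s)}{s}=R$.
\end{proof}

\subsection{The SMG Method}

Given $\eps\in(0,1]$, set
\begin{equation}
\ell:=20+6\ln\frac{\kappa nR}{\eps},\quad\beta:=\frac{100\ell}{\eps},\quad\gamma:=\frac1{2(1+\kappa)},\quad\eta:=\frac{\gamma}{32\ell\beta},\quad b:=\frac1{nR},\quad T:=\Big\lceil\frac\ell\eta\Big\rceil,\label{eq:param}
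\end{equation}
and let $\pi$ be the polynomial of Lemma~\ref{lem:poly}. Since $\ell\ge20$ implies $e^{\ell/2}\ge50\ell^2$, and $e^{\ell/2}=e^{10}(\kappa nR/\eps)^3$, we have
\begin{equation}
e^\ell\ge10^6\ell^2(\kappa nR/\eps)^3.\label{eq:ell}
\end{equation}
Also $r=(1-\eta)^{-\kappa}\le2$, because $\kappa\eta\le1/2$.

\begin{algorithm}[t]
\caption{The Sketched Multiplicative Gradient (SMG) Method}\label{algo:SMG}
\begin{algorithmic}
\State {\bf Input}: a feasible $X_0$, a bound $R\ge\lambda_{\max}(\nabla F(X_0))$, an accuracy $\eps\in(0,1]$
\State {\bf Initialize}: shift $f$ so that $F(X_0)=0$, and set $Z_0:=RX_0$ and $\barw_0:=w_0:=\omega(\rvA Z_0)$
\State {\bf At iteration $t=0,\ldots,T-1$}: draw an independent $g_t\sim\mathcal N(0,I)$ and set
\begin{align*}
x_t&:=(\beta-1)\barw_t+\gamma w_t,&\Theta_t&:=\rvA^*x_t-\beta I,\\
v_t&:=\sqrt b\,\pi(\Theta_t)g_t,&Z_{t+1}&:=(1-\eta)Z_t+\eta v_tv_t^\top,\\
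w_{t+1}&:=\omega(\rvA Z_{t+1}),&\barw_{t+1}&:=(1-\eta)\barw_t+\eta w_{t+1}
\end{align*}
\State {\bf Output}: $\hat X:=Z_T/\tr Z_T$ and $\hat w:=\barw_T/(1+\eps/50)$
\end{algorithmic}
\end{algorithm}

The method is stated in Algorithm~\ref{algo:SMG}. Unrolling~\eqref{eq:GMG} shows that GMG exponentiates the sum of the past log-gradients. SMG exponentiates a discounted sum of the past gradients $\rvA^*w_t$ themselves, which is again of the form $\rvA^*x_t$. It then keeps a single Gaussian sample whose covariance approximates this exponential. The term $\gamma w_t$ gives the newest gradient about $32\ell$ times its weight in the discounted sum.

No $n\times n$ matrix is ever formed. The vector $\rvA Z_t$ is updated with one query, and $Z_t$ is represented by $X_0$ and $v_0,\ldots,v_{t-1}$. Thus an iteration uses $\deg\pi+1=O(\ell/\sqrt\eps)$ queries and one evaluation of $\omega$.

\subsection{Convergence Rate Analysis}

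Throughout this subsection, Assumption~\ref{assump:mono} holds and $F(X_0)=0$. By Lemma~\ref{lem:LH}(i), $0\le F^*\le\ln R$. Hence
\begin{equation}
bn=1/R\le\tau\le1,\qquad\text{and}\qquad\rvA^*w_0=R^{-\kappa}\nabla F(X_0)\preceq I.\label{eq:init}
\end{equation}
We introduce the quantities
\begin{gather*}
\Phi(x):=b\tr\exp(\rvA^*x-\beta I),\qquad Y_t:=b\exp\Theta_t,\qquad B_t:=r\rvA^*w_t,\\
d_t:=rw_t-w_{t+1},\qquad u_t:=(\beta-1)(\Lambda(\barw_t)-1),\qquad\Gamma_t:=\Gamma(Z_t,\barw_t),
\end{gather*}
and the auxiliary sequence
\[
z_0:=\beta w_0,\qquad z_{t+1}:=x_t-(\gamma/r)d_t=(\beta-1)\barw_t+(\gamma/r)w_{t+1}.
\]
Proposition~\ref{prop:mono} gives $0\le d_t\le rw_t$. The vector $rw_t$ is the gradient that would result from the sample $v_t=0$, and $d_t$ is the correction caused by the actual sample. Let $\bbE_t$ denote expectation given $g_0,\ldots,g_{t-1}$.

\begin{lemma}\label{lem:bounds}
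For all $t\ge0$, we have $(\beta-1)\barw_t\le z_t$ and $x_t\le(1-\eta)z_t+\eta\beta rw_t$. If $u_t\le\ell$, then also
\[
\Lambda(\barw_t)\le1+\eps/50,\qquad\gamma\rvA^*w_t\preceq I,\qquad B_t\preceq8\kappa I,\qquad-\beta I\preceq\Theta_t\preceq\ell I.
\]
\end{lemma}

\begin{proof}
The first two claims are immediate for $t=0$. For $t\ge1$, since $\gamma/r\ge\beta\eta$,
\[
z_t-(\beta-1)\barw_t=(\beta-1)\eta\barw_{t-1}+[\gamma/r-(\beta-1)\eta]w_t\ge0.
\]
Moreover,
\[
(1-\eta)z_t+\eta\beta rw_t-x_t=\big[\gamma\big((1-\eta)^{1+\kappa}-1\big)+\eta\beta(r-1)+\eta\big]w_t\ge\eta\big[1-\gamma(1+\kappa)\big]w_t\ge0.
\]
If $u_t\le\ell$, then $\Lambda(\barw_t)\le1+2\ell/\beta=1+\eps/50\le2$. Proposition~\ref{prop:mono} then gives $\rvA^*w_t\preceq2(1+\kappa)I=I/\gamma$, and so $B_t\preceq8\kappa I$. Finally, $\Theta_t=(\beta-1)(\rvA^*\barw_t-I)+\gamma\rvA^*w_t-I\preceq\ell I$, and $\Theta_t\succeq-\beta I$ because $x_t\ge0$.
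\end{proof}

The next two lemmas hold for every realization of the samples. Their last terms have opposite signs, and the analysis rests on this fact.

\begin{lemma}\label{lem:primal}
For all $t\ge0$,
\[
\Gamma_{t+1}\le(1-\eta)\Gamma_t-\eta\ip{v_tv_t^\top}{B_t-I}+\eta\ip{v_tv_t^\top}{\rvA^*d_t}.
\]
\end{lemma}

\begin{proof}
Let $s_t:=\rvA Z_t$ and $a_t:=\rvA(v_tv_t^\top)$, so that $(1-\eta)(s_t-s_{t+1})=\eta(s_{t+1}-a_t)$. By the concavity of $\psi$ and~\eqref{eq:conj},
\begin{align*}
(1-\eta)\psi(s_t)&\le(1-\eta)\psi(s_{t+1})+\eta\ip{w_{t+1}}{s_{t+1}-a_t}\\
&=\psi(s_{t+1})-\eta\psi^\circ(w_{t+1})-\eta\ip{w_{t+1}}{a_t}.
\end{align*}
We also have $\psi^\circ(\barw_{t+1})\le(1-\eta)\psi^\circ(\barw_t)+\eta\psi^\circ(w_{t+1})$ and $\tr Z_{t+1}=(1-\eta)\tr Z_t+\eta\|v_t\|^2$. Adding the three relations gives $\Gamma_{t+1}\le(1-\eta)\Gamma_t-\eta\ip{v_tv_t^\top}{\rvA^*w_{t+1}-I}$. It remains to substitute $\rvA^*w_{t+1}=B_t-\rvA^*d_t$.
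\end{proof}

\begin{lemma}\label{lem:dual}
If $u_t\le\ell$, then
\[
\Phi(z_{t+1})/\beta\le(1-\eta)\Phi(z_t)/\beta+\eta\tau/\beta+\eta\ip{Y_t}{B_t-I}-8\ell\eta\ip{Y_t}{\rvA^*d_t}.
\]
\end{lemma}

\begin{proof}
The function $\Phi$ is convex, with $\Phi(x_t)=\tr Y_t$ and $\nabla\Phi(x_t)=\rvA Y_t\ge0$. By Lemma~\ref{lem:bounds}, $(1-\eta)(z_t-x_t)\ge\eta(x_t-\beta rw_t)$. Therefore
\begin{align*}
(1-\eta)\Phi(z_t)&\ge(1-\eta)\Phi(x_t)+\eta\ip{Y_t}{\rvA^*x_t-\beta B_t}\\
&=\Phi(x_t)-\eta\ip{Y_t}{I-\Theta_t}-\eta\beta\ip{Y_t}{B_t-I}.
\end{align*}
Since $e^\theta(1-\theta)\le1$ for all real $\theta$, we have $\ip{Y_t}{I-\Theta_t}\le bn\le\tau$.

Next, $0\preceq(\gamma/r)\rvA^*d_t\preceq\gamma\rvA^*w_t\preceq I$ by Lemma~\ref{lem:bounds}. Hence Lemma~\ref{lem:GT} gives
\[
\Phi(z_{t+1})\le\Phi(x_t)-\frac{\gamma}{2r}\ip{Y_t}{\rvA^*d_t}.
\]
Combine the two displays, and use $\gamma/(2r\beta)\ge\gamma/(4\beta)=8\ell\eta$.
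\end{proof}

Our potential function is
\[
M_t:=\frac{\Gamma_t+\Phi(z_t)/\beta}{\tau}+\frac{2\ell}{\beta}.
\]

\begin{lemma}\label{lem:drift}
\emph{(i)} $M_0\le2R^2$, and $M_t\ge\gap(Z_t,\barw_t)\ge0$ for all $t$.

\noindent\emph{(ii)} If $u_t>\ell$, then $M_t\ge e^\ell/(6nR\beta)$.

\noindent\emph{(iii)} If $u_t\le\ell$, then $\bbE_tM_{t+1}\le(1-\eta)M_t+\eta\eps/25$.
\end{lemma}

\begin{proof}
{\em Parts (i) and (ii).} By~\eqref{eq:conj}, $\Gamma_0=R-\ip{w_0}{\rvA Z_0}\le R$. By~\eqref{eq:init}, $\Phi(z_0)\le bn\le\tau$. Thus $M_0\le R^2+(1+2\ell)/\beta\le2R^2$.

Since $z_t\ge(\beta-1)\barw_t$, we have $\Phi(z_t)\ge be^{u_t-1}$. Proposition~\ref{prop:gap}, $\tau\le1$ and $\beta\le2(\beta-1)$ now give
\[
M_t\ge\gap(Z_t,\barw_t)+\frac1\beta\Big[\frac{e^{u_t-1}}{nR}-2(u_t)_++2\ell\Big].
\]
If $u_t\le\ell$, the bracket is nonnegative. If $u_t>\ell$, then $2u_t\le e^{u_t}/(5nR)$ by~\eqref{eq:ell}. As $1/e-1/5\ge1/6$, the bracket is then at least $e^\ell/(6nR)$.

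{\em Part (iii).} Given the past, $v_t\sim\mathcal N(0,\Sigma_t)$ with $\Sigma_t:=b\pi(\Theta_t)^2$. By Lemmas~\ref{lem:poly} and~\ref{lem:bounds}, the trace norm of $\Sigma_t-Y_t$ is at most $bne^{-\ell}\le\tau e^{-\ell}$, and $\tr\Sigma_t\le2\tau e^\ell$. In particular,
\begin{equation}
\bbE_t\ip{Y_t-v_tv_t^\top}{B_t-I}\le8\kappa\tau e^{-\ell}.\label{eq:bias}
\end{equation}
The vector $d_t$ depends on $v_t$, but it always satisfies $0\le d_t\le rw_t$. So for each $j$,
\[
(d_t)_j\,v_t^\top A_jv_t\le8\ell\,(d_t)_j\ip{A_j}{\Sigma_t}+r(w_t)_j\big(v_t^\top A_jv_t-8\ell\ip{A_j}{\Sigma_t}\big)_+.
\]
Sum over $j$, apply Lemma~\ref{lem:tail} with $K=8\ell$, and use $0\preceq\rvA^*d_t\preceq B_t\preceq8\kappa I$. This gives
\begin{align}
\bbE_t\ip{v_tv_t^\top}{\rvA^*d_t}&\le8\ell\,\bbE_t\ip{\Sigma_t}{\rvA^*d_t}+3e^{-2\ell}\ip{\Sigma_t}{B_t}\notag\\
&\le8\ell\,\bbE_t\ip{Y_t}{\rvA^*d_t}+(64\ell+48)\kappa\tau e^{-\ell}.\label{eq:noise}
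\end{align}
Now add the inequalities of Lemmas~\ref{lem:primal} and~\ref{lem:dual}, take $\bbE_t$, and apply~\eqref{eq:bias} and~\eqref{eq:noise}. The terms containing $d_t$ cancel. By~\eqref{eq:ell}, the remaining error $(64\ell+56)\kappa\tau e^{-\ell}$ is at most $\tau/\beta$. Hence
\[
\bbE_tM_{t+1}\le(1-\eta)M_t+\eta(2+2\ell)/\beta\le(1-\eta)M_t+\eta\eps/25.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:rate}
Under Assumption~\ref{assump:mono}, with probability at least $0.85$, the output of Algorithm~\ref{algo:SMG} satisfies
\[
\rvA^*\hat w\preceq I\qquad\text{and}\qquad F^*-F(\hat X)\le D(\hat w)-F(\hat X)\le\eps.
\]
The algorithm performs $T=O(\kappa\ell^3/\eps)$ iterations and $O(\kappa\ell^4/\eps^{3/2})$ queries, where $\ell=O(\ln(2\kappa nR/\eps))$.
\end{theorem}

\begin{proof}
The counts follow from~\eqref{eq:param} and Lemma~\ref{lem:poly}. Let $\nu$ be the first $t$ with $u_t>\ell$. By Lemma~\ref{lem:drift}(i) and~(iii),
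\[
\bbE M_{\min\{T,\nu\}}\le2R^2+T\eta\eps/25\le R^2\ell.
\]
So Lemma~\ref{lem:drift}(ii), Markov's inequality and~\eqref{eq:ell} give $\bbP(\nu\le T)\le6nR^3\beta\ell e^{-\ell}\le10^{-3}$.

Next let $\mu_t:=\bbE[M_t\mathbf 1_{\{\nu>t\}}]$. Since $M_{t+1}\ge0$, Lemma~\ref{lem:drift}(iii) gives $\mu_{t+1}\le(1-\eta)\mu_t+\eta\eps/25$. Therefore
\[
\mu_T\le2R^2e^{-\ell}+\eps/25\le\eps/20.
\]
By Markov's inequality again, with probability at least $1-10^{-3}-1/8>0.85$ we have both $\nu>T$ and $\gap(Z_T,\barw_T)\le2\eps/5$.

Suppose that this event occurs. Lemma~\ref{lem:bounds} gives $\rvA^*\hat w\preceq I$, so $F^*\le D(\hat w)$. Since $1-e^{-\Delta(\barw_T)}\le1/2$, we have $\Delta(\barw_T)\le2(1-e^{-\Delta(\barw_T)})$. Consequently,
\[
D(\hat w)-F(\hat X)\le\ln(1+\eps/50)+\Delta(\barw_T)+F^*-F(\hat X)\le\eps/50+2\,\gap(Z_T,\barw_T)\le\eps.\qedhere
\]
\end{proof}

\begin{remark}
With the start of Proposition~\ref{prop:start}, the success probability exceeds $2/3$, we have $\ell=O(\ln(2\kappa nm/\eps))$, and $\hat X$ has rank at most $T+1$. None of these bounds depends on the entries of the $A_j$.
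\end{remark}

\section{Function Classes Satisfying Assumption~\ref{assump:mono}}\label{sec:function}

In this section we always use the start of Proposition~\ref{prop:start}.

\subsection{Power Means}

For $1\le\kappa<\infty$, the function $f_\kappa$ in~\eqref{eq:power} is concave and LH, and $\omega_j(s)=p_js_j^{-\kappa}$. So it satisfies Assumption~\ref{assump:mono} with the same $\kappa$, and $\omega$ costs $O(m)$ operations. By the power mean inequality, $f_\kappa(s)$ is nonincreasing in $\kappa$. Keeping only the term of the smallest $s_j$ in~\eqref{eq:power} shows that
\begin{equation}
f_\infty\le f_\kappa\le f_\infty+\eps/2\qquad\text{for all }\kappa\ge\kappa_0:=1+(2/\eps)\ln(1/{\min}_jp_j).\label{eq:cap}
\end{equation}

\begin{corollary}\label{cor:power}
Let $f=f_\kappa$ with $\kappa\in[1,\infty]$, and let $\eps\in(0,1]$. With probability at least $2/3$, SMG finds an $\eps$-optimal solution of~\eqref{eq:P} using $\tO(\min\{\kappa,1/\eps\}\,\eps^{-3/2})$ queries and $O(N)$ operations per query. In particular, it solves~\eqref{eq:QST} in time $O(N\eps^{-3/2}\ln^4(2nm/\eps))$.
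\end{corollary}

\begin{proof}
If $\kappa\le\kappa_0$, apply Theorem~\ref{thm:rate}. Otherwise apply it to $f_{\kappa_0}$ with accuracy $\eps/2$. By~\eqref{eq:cap}, $0\le f_{\kappa_0}-f_\kappa\le\eps/2$, so the output is $\eps$-optimal for $f_\kappa$.
\end{proof}

\begin{corollary}\label{cor:positive}
Let $\eps\in(0,1]$. With probability at least $2/3$, SMG finds $\eps$-optimal solutions of both~\eqref{eq:PACK} and~\eqref{eq:COV}, using $O(\eps^{-5/2}\ln^5(2nm/\eps))$ queries and $O(N)$ operations per query.
\end{corollary}

\begin{proof}
Take $p_j=1/m$, and apply Theorem~\ref{thm:rate} to $f_{\kappa_0}$ with accuracy $\eps/2$. Then $y:=\hat w$ is feasible for~\eqref{eq:PACK}, and $X:=\hat X/\min_j\ip{A_j}{\hat X}$ is feasible for~\eqref{eq:COV}. By~\eqref{eq:cap}, $\ln\tr X\le-F(\hat X)+\eps/2$. Taking $s=(1,\ldots,1)$ in the definition of $D$ gives $D(\hat w)\ge-\ln\sum_jy_j$. Hence
\[
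\textstyle\ln\tr X-\ln\sum_jy_j\le D(\hat w)-F(\hat X)+\eps/2\le\eps.
\]
Since $\sum_jy_j\le\OPT\le\tr X$, both solutions are $\eps$-optimal.
\end{proof}

\subsection{The Objectives Treated by the GMG Method}

The convergence of GMG over PSD cones is established in~\cite[Section~5.3]{Zhao} for the following class. After scaling, $f$ is concave, LH and three times differentiable with $\nabla f>0$. In addition, either $\phi=f$, or $\phi=e^{\rho f}$ for some $\rho>0$, satisfies
\begin{equation}
\mathrm D\phi(s)[e_j]\ \mathrm D^3\phi(s)[e_j,d,d]\ge2\big(\mathrm D^2\phi(s)[e_j,d]\big)^2,\qquad\forall\,s>0,\ \ \forall\,d\in\bbR^m,\ \ \forall\,j\in[m].\label{eq:zhao}
\end{equation}
This class contains $f_1$ and the logarithms of the $\ell_q$ quasi-norms with $0<q<1$.

\begin{prop}
Every such $f$ satisfies Assumption~\ref{assump:mono} with $\kappa=1$.
\end{prop}

\begin{proof}
Condition~\eqref{eq:zhao} says that $1/\nabla_j\phi$ is concave on $\bbR^m_{++}$. A positive concave function on a half-line $[0,\infty)$ is nondecreasing. Hence $1/\nabla_j\phi$ is nondecreasing along every nonnegative direction, and $\nabla\phi$ is order-reversing. If $\phi=e^{\rho f}$, then $\nabla f=\nabla\phi/(\rho\phi)$ with $\phi$ increasing, so $\nabla f$ is order-reversing as well.
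\end{proof}

\noindent SMG therefore solves this entire class with $\tO(\eps^{-3/2})$ queries.

\section{Lower Bounds on the Number of Queries}\label{sec:lower}

\subsection{The Hard Instances}

Let $\calQ$ consist of the $n^2$ unit vectors $e_i$ $(i\in[n])$ and $(e_i\pm e_k)/\sqrt2$ $(i<k)$. Our instances have $m=n^2+1$ matrices:
\begin{equation}
A_0:=(W+3I)/5\ \ \text{with }W\sim\mathrm{GOE}(n),\qquad A_q:=n\,qq^\top\ \ \text{for }q\in\calQ.\label{eq:hard}
\end{equation}
For the power means we use the weights $p_0=1/2$ and $p_q=1/(2n^2)$.

The matrices $A_q$ have two properties that we need. First, their average is $I$. Second, let $M$ be symmetric with $M_{ii}\ge\sum_{k\ne i}|M_{ik}|$ for all $i$. Then $M=\sum_qy_qA_q$ with $y\ge0$ and $\sum_qy_q=\tr(M)/n$. To see this, match each off-diagonal entry with one vector $(e_i\pm e_k)/\sqrt2$, and the remaining diagonal with the $e_i$.

Below, $n\to\infty$ as $\eps\to0$. We say that an event is \emph{typical} if its probability tends to one as $\eps\to0$, uniformly over the algorithms considered. By Lemma~\ref{lem:rigid}, it is typical that $A_0\succ0$, so that~\eqref{eq:hard} is a valid instance.

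Only $W$ is unknown, so a query amounts to a product $Wv$. By fixing the random seed, it suffices to show that every deterministic algorithm with $T$ queries typically fails. We may assume that it makes exactly $T$ queries, even on invalid instances. We may also assume that the queries are orthonormal, since the component of a query in the span of the earlier ones gives no new information. Thus Lemma~\ref{lem:cond} applies.

\subsection{The Packing Problem}

A good packing solution for~\eqref{eq:hard} must use the $A_q$ to cancel the top of the spectrum of $W$. We choose $n$ as large as possible subject to this being feasible. Tuning the dimension to the accuracy in this way is an idea from~\cite{BHSW}.

\begin{theorem}\label{thm:lb_pack}
There are absolute constants $c,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Suppose that a randomized algorithm returns an $\eps$-optimal solution of~\eqref{eq:PACK} with probability at least $2/3$ on every instance with $n=\lfloor(40\eps)^{-7/2}\rfloor$ and $m=n^2+1$. Then it makes at least $c\,\eps^{-5/2}$ queries in the worst case.
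\end{theorem}

\begin{proof}
Let $\delta:=n^{-2/7}\ge40\eps$ and $T:=\lfloor\delta n/1000\rfloor$. Then $T=\Theta(\eps^{-5/2})$ and $n^{-1/2}=o(\delta)$.

{\em Step 1: typically $\OPT\ge1+\delta/10$.} Let $E$ be the positive part of the matrix $W-(2-\delta)I$, so that $W-E\preceq(2-\delta)I$. By Lemma~\ref{lem:rigid}, typically $\|E\|\le2\delta$ and $E$ has rank at most $(2\delta)^{3/2}n\le3\delta^{3/2}n$. In that case
\[
\|E\|_F^2\le12\delta^{7/2}n=12\qquad\text{and}\qquad\tr E\le6\delta^{5/2}n.
\]
The eigenvectors of $W$ are Haar distributed. So by~\ref{S3} with $a=1/(2\sqrt n)$, we have $\|Ee_i\|\le4/\sqrt n$ for all $i$, except with probability $2n\exp(-c_0/(16\delta^2))=o(1)$. Every row of $E$ then has $\ell_1$ norm at most $4$. Therefore $I-E/4=\sum_qy_qA_q$ with $y\ge0$ and $\sum_qy_q\ge1-2\delta^{5/2}$. With $y_0:=5/4$, we get
\[
y_0A_0+\sum_qy_qA_q=\frac{W-E+7I}{4}\preceq\frac{9-\delta}{4}\,I.
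\]
After rescaling $y$, this gives $\OPT\ge(9-8\delta^{5/2})/(9-\delta)\ge1+\delta/10$ for small $\delta$.

{\em Step 2: typically, the output after $T$ queries is infeasible or has value at most $1+\delta/200$.} Condition on the answers. They determine the output $y$, the matrix $M:=\sum_qy_qA_q$, and the number $S:=\sum_qy_q=\tr(M)/n$. If $A_0\succeq0$, then feasibility requires $y\ge0$ and $M\preceq I$, so we assume both.

Let $\mathcal E$ be the orthogonal complement of the queries, of dimension $n':=n-T$. By Lemma~\ref{lem:cond}, the compression of $W$ to $\mathcal E$ is $\sqrt{n'/n}$ times a $\mathrm{GOE}(n')$ matrix. Let $u$ be its top unit eigenvector, with a random sign. Then $u$ is uniform on the unit sphere of $\mathcal E$. By Lemma~\ref{lem:rigid}, typically $u^\top Wu\ge(1-\delta/1000)(2-o(\delta))$, and hence
\[
u^\top A_0u\ge1-\delta/500.
\]
Since $0\preceq M\preceq I$, the compression of $M$ to $\mathcal E$ has trace at least $(nS-T)_+$ and squared Frobenius norm at most $n'$. By~\ref{S2}, $u^\top Mu$ has mean at least $S-\delta/1000$ and variance at most $2/n'=o(\delta^2)$. So typically $u^\top Mu\ge S-\delta/500$. If $y$ is feasible, it follows that
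\[
1\ge y_0\,u^\top A_0u+u^\top Mu\ge(1-\delta/500)(y_0+S)-\delta/500.
\]
Thus $y_0+S\le1+\delta/200$ for small $\delta$.

Finally, $(1+\delta/10)/(1+\delta/200)\ge1+\delta/20\ge1+2\eps>e^\eps$. So the output is typically not $\eps$-optimal.
\end{proof}

\subsection{Power Means, Covering and Tomography}

Here the lower bound is a product of two factors. An algorithm with $T$ queries can find only $O(T\sqrt\eps)$ directions near the top of the spectrum of $W$, whereas a good solution must be spread over $\Omega(\min\{\kappa,1/\eps\}/\eps)$ such directions. In this subsection, $n:=\lceil\eps^{-8}\rceil$.

The first lemma is a counting version of the fact that a nilpotent contraction has numerical radius less than one (cf.~\cite{HH}).

\begin{lemma}\label{lem:nilpotent}
Let $B$ be a nilpotent operator on $\bbR^d$ with $\|B\|\le1$, and let $0<\sigma<1$. Then $H:=I-(B+B^\top)/2$ has at most $9d\sigma$ eigenvalues in $[0,\sigma^2]$.
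\end{lemma}

\begin{proof}
Let $a:=1-\sigma$ and $C:=(I-aB)^{-1}$. Then
\[
C+C^\top-I=C^\top(I-a^2B^\top B)C\succeq\sigma\,C^\top C.
\]
Since $B$ is nilpotent, $\tr C=d$. Taking traces therefore gives $\|C\|_F^2\le d/\sigma$.

Suppose that $H$ has $k$ eigenvalues in $[0,\sigma^2]$. For a unit vector $x$ in the span of the corresponding eigenvectors, $\|x-Bx\|^2\le2x^\top Hx\le2\sigma^2$. Hence $\|(I-aB)x\|\le3\sigma$. So $C$ has $k$ singular values that are at least $1/(3\sigma)$, and $k/(9\sigma^2)\le d/\sigma$.
\end{proof}

\begin{lemma}\label{lem:lowrank}
Let $X\in\calS_n$ be the output of a deterministic algorithm with $1\le T\le\eps^{-5/2}$ queries. Typically, either $\ip{W}{X}<2-30\eps$, or $\sum_{i>k}\lambda_i(X)\le1/4$ for some integer $k\le162\,T\sqrt\eps$.
\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{lem:cond}, and let $V:=[v_1\cdots v_T]$ and $\Xi:=[\xi_1\cdots\xi_T]$. The variable $n\|\xi_t\|^2$ is $\chi^2$ with $n-t$ degrees of freedom, and $\bbE\ip{\xi_{t'}}{\xi_t}^2\le1/n$ for $t'<t$. Hence
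\[
\bbE\|\Xi^\top\Xi-I\|_F^2\le T\big(2/n+T^2/n^2\big)+T^2/n\le4T^2/n\le4\eps^3.
\]
Also $\bbE\sum_t\zeta_t^2=2T/n$. Since $X$ is determined by the answers and $\|X\|_F\le1$, we have $\bbE\ip{\Pi_TW\Pi_T}{X}^2\le2/n$. By Markov's inequality, it is typical that
\[
\|\Xi\|\le1+\eps,\qquad{\max}_t|\zeta_t|\le\eps,\qquad\ip{\Pi_TW\Pi_T}{X}\le\eps.
\]
Assume these bounds, and let $B:=\Xi V^\top/(1+\eps)$. Then $\|B\|\le1$, and~\eqref{eq:decomp} gives $\ip{W}{X}\le2(1+\eps)\ip{B}{X}+2\eps$. So if $\ip{W}{X}\ge2-30\eps$, the PSD matrix $H:=I-(B+B^\top)/2$ satisfies $\ip{H}{X}\le17\eps$.

Since $\xi_t$ is orthogonal to $v_1,\ldots,v_t$, the matrix $V^\top\Xi$ is strictly triangular, and so $B$ is nilpotent. Moreover, $B$ maps the span of all the $v_t$ and $\xi_t$ into itself and vanishes on its orthogonal complement. Apply Lemma~\ref{lem:nilpotent} on this span, with $d\le2T$ and $\sigma=9\sqrt\eps$. The spectral projector $\Pi$ of $H$ for the interval $[0,81\eps]$ then has rank $k\le162\,T\sqrt\eps$. Finally,
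\[
\textstyle\sum_{i>k}\lambda_i(X)\le\ip{I-\Pi}{X}\le\ip{H}{X}/(81\eps)\le1/4.\qedhere
\]
\end{proof}

The next lemma is a robust form of the fact that a perturbed identity matrix has high rank (cf.~\cite{Alon}).

\begin{lemma}\label{lem:spread}
Let $X\in\calS_n$ and $s_q:=\ip{A_q}{X}$. Suppose that $n^{-2}\sum_q(1-s_q)_+^2\le\rho^2$, where $2/\sqrt n\le\rho\le1/80$. If $\sum_{i>k}\lambda_i(X)\le1/4$, then $k\ge(58\rho)^{-2}$.
\end{lemma}

\begin{proof}
The average of the $s_q$ is one, so $n^{-2}\sum_q|s_q-1|=2n^{-2}\sum_q(1-s_q)_+\le2\rho$. Put $a_i:=nX_{ii}$. The value of $s_q$ at $q=e_i$ is $a_i$, and its values at $q=(e_i\pm e_j)/\sqrt2$ are $(a_i+a_j)/2\pm nX_{ij}$. By the triangle inequality,
\[
\textstyle n^{-2}\sum_{i,j\in[n]}|(a_i+a_j)/2-1|\le2\rho.
\]
The average of the $a_j$ is one, so Jensen's inequality in $j$ gives $n^{-1}\sum_i|a_i-1|\le4\rho$.

Let $\calJ:=\{i:a_i\le1+20\rho\}$, and let $X_\calJ$ be the corresponding principal submatrix. At most $n/5$ indices lie outside $\calJ$. Hence $\tr X_\calJ\ge1-1/5-4\rho\ge3/4$. For $i<j$ in $\calJ$, one of the two vectors $q=(e_i\pm e_j)/\sqrt2$ satisfies
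\[
n|X_{ij}|=(a_i+a_j)/2-s_q\le20\rho+(1-s_q)_+.
\]
Squaring and summing gives $\|X_\calJ\|_F^2\le4/n+800\rho^2+4\rho^2\le(29\rho)^2$, where $4/n$ bounds the diagonal. By interlacing, $\sum_{i>k}\lambda_i(X_\calJ)\le1/4$. Therefore $1/2\le\sum_{i\le k}\lambda_i(X_\calJ)\le29\rho\sqrt k$.
\end{proof}

\begin{theorem}\label{thm:lb_power}
There are absolute constants $c,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$ and $\kappa\in[1,\infty]$. Suppose that a randomized algorithm returns an $\eps$-optimal solution of~\eqref{eq:P} with $f=f_\kappa$, with probability at least $2/3$, on every instance with $n=\lceil\eps^{-8}\rceil$, $m=n^2+1$ and the weights above. Then it makes at least
\[
c\,\min\{\kappa,1/\eps\}\,\eps^{-3/2}
\]
queries in the worst case. In particular, \eqref{eq:QST} requires $c\,\eps^{-3/2}$ queries and~\eqref{eq:COV} requires $c\,\eps^{-5/2}$ queries.
\end{theorem}

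\begin{proof}
Let $\bar\kappa:=\min\{\kappa,1/\eps\}$, and consider a deterministic algorithm with $1\le T\le\eps^{-5/2}$ queries.

{\em Step 1: the optimal value.} Let $\Pi$ project onto the top $k_0:=\lceil\eps^{-3}\rceil$ eigenvectors of $W$. By Lemma~\ref{lem:rigid}, typically $A_0\preceq(1+\eps)I$ and $\ip{A_0}{\Pi/k_0}\ge1-\eps$. By~\ref{S4} and a union bound, $\ip{A_q}{\Pi/k_0}\ge1-\eps$ for all $q\in\calQ$, except with probability $n^2e^{-1/(4\eps)}=o(1)$. Since $f_\kappa\ge f_\infty$, typically $F^*\ge\ln(1-\eps)\ge-2\eps$.

{\em Step 2: properties of an $\eps$-optimal solution.} Assume the events of Step~1. Let $X$ be $\eps$-optimal and $s:=\rvA X$. Then $f_1(s)\ge f_{\bar\kappa}(s)\ge f_\kappa(s)\ge-3\eps$. The $s_q$ have average one, so $f_1(s)\le\frac12\ln s_0$. Hence $s_0\ge1-6\eps$, that is,
\begin{equation}
\ip{W}{X}\ge2-30\eps.\label{eq:energy}
\end{equation}
Now let $\varphi(z):=\int_1^zu^{-\bar\kappa}\,\mathrm du$ for $z>0$. Since $\bar\kappa\eps\le1$,
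\[
\textstyle\sum_jp_j\varphi(s_j)=\varphi\big(e^{f_{\bar\kappa}(s)}\big)\ge\varphi(e^{-3\eps})\ge-3\eps e^{3\bar\kappa\eps}\ge-61\eps.
\]
Also $\sum_jp_j(s_j-1)=(s_0-1)/2\le\eps$. Because $u^{-\bar\kappa}\ge1+\bar\kappa(1-u)$, we have $z-1-\varphi(z)\ge(\bar\kappa/2)(1-z)_+^2$ for all $z>0$. Combining these three facts gives
\begin{equation}
\textstyle n^{-2}\sum_q(1-s_q)_+^2\le248\,\eps/\bar\kappa\le\rho^2,\qquad\text{where }\rho:=16\sqrt{\eps/\bar\kappa}.\label{eq:rho}
\end{equation}
For small $\eps$, we have $2/\sqrt n\le\rho\le1/80$.

{\em Step 3: conclusion.} By~\eqref{eq:energy}, \eqref{eq:rho} and Lemmas~\ref{lem:lowrank} and~\ref{lem:spread}, the output is typically not $\eps$-optimal unless $162\,T\sqrt\eps\ge(58\rho)^{-2}$. This condition implies $T\ge10^{-9}\bar\kappa\,\eps^{-3/2}$, which proves the first claim. For~\eqref{eq:COV}, note that if $X$ is $\eps$-optimal, then $X/\tr X$ is $\eps$-optimal for~\eqref{eq:P} with $f=f_\infty$.
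\end{proof}

\begin{remark}
In both theorems, $m$, $n$ and $1/\min_jp_j$ are polynomial in $1/\eps$. So on the hard instances, the bounds of Corollaries~\ref{cor:power} and~\ref{cor:positive} exceed the lower bounds only by a power of $\ln(1/\eps)$.
\end{remark}

\section{Comparison of Computational Complexity With Related FOMs}\label{sec:compare}

Table~\ref{tab:complexity} summarizes the results, and we comment on each problem in turn.

\begin{table}[h]\centering\renewcommand{\arraystretch}{1.5}
\caption{Operation counts of earlier FOMs and of SMG, and the optimal number of queries up to logarithmic factors. The GMG entry for~\eqref{eq:QST} is for dense rank-one data, for which $N=\Theta(mn)$.}\label{tab:complexity}
\medskip
\begin{tabular}{|c|c|c|c|}\hline
Problem&Earlier FOMs&SMG&Queries\\\hline
\eqref{eq:PACK}, \eqref{eq:COV}&$\tO(N/\eps^{9/2})$, from~\cite{ALO,PTZ}&$\tO(N/\eps^{5/2})$&$\eps^{-5/2}$\\\hline
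\eqref{eq:QST}&$\tO(Nn/\eps)$, GMG~\cite{LCL,Zhao}&$\tO(N/\eps^{3/2})$&$\eps^{-3/2}$\\\hline
\eqref{eq:P} with $f_\kappa$, $1\le\kappa\le1/\eps$&---&$\tO(\kappa N/\eps^{3/2})$&$\kappa\,\eps^{-3/2}$\\\hline
\end{tabular}
\end{table}

\noindent\underline{\eqref{eq:PACK} and~\eqref{eq:COV}}: The bound proved in~\cite{ALO} is $\tO(N/\eps^6)$. The table credits that method with the improved iteration count announced there, and with Chebyshev in place of Taylor approximation. SMG gains a further factor $\eps^{-2}$, because it needs one random vector per iteration instead of $\tO(\eps^{-2})$.

\medskip\noindent\underline{\eqref{eq:QST}}: For dense rank-one data, GMG costs $O(mn^2\ln(n)/\eps)$ operations, and the Frank--Wolfe method of~\cite{ZF} costs $O(m^2n^2/\eps)$ (see~\cite[Table~1]{Zhao}). SMG costs $\tO(mn/\eps^{3/2})$. Up to logarithmic factors, it is faster than GMG whenever $n>\eps^{-1/2}$, and it also benefits from sparse data. The stochastic method of~\cite{TCL} takes $\tO(n^3/\eps^2)$ operations independently of $m$, and it remains preferable when $m$ is very large.

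\medskip\noindent\underline{Scope of the lower bounds}: Theorems~\ref{thm:lb_pack} and~\ref{thm:lb_power} concern algorithms that access the data through products and return a solution. They do not restrict algorithms that read individual entries, and they say nothing about estimating only the optimal value. We do not know whether either relaxation allows a smaller exponent.

\appendix
\section{Proofs in Section~\ref{sec:background}}\label{app:background}

\noindent{\bf Proof of Lemma~\ref{lem:GT}.} The Golden--Thompson inequality~\cite{Golden,Thompson} gives $\tr\exp(\Theta-E)\le\ip{\exp\Theta}{\exp(-E)}$. Since $e^{-x}\le1-x/2$ on $[0,1]$, we have $\exp(-E)\preceq I-E/2$.\qed

\medskip\noindent{\bf Proof of Lemma~\ref{lem:poly}.} By~\cite[Theorem~4.1]{SV}, for $a>0$ and $0<\delta<1$ there is an explicit polynomial $P$ of degree $O(\sqrt{\max\{a,\ln(1/\delta)\}\ln(1/\delta)})$ with $|P(x)-e^{-x}|\le\delta$ on $[0,a]$. Take $a=\beta$, $\delta=e^{-2\ell}/3$ and $\pi(\theta):=e^{\ell/2}P((\ell-\theta)/2)$. Then $|\pi(\theta)^2-e^\theta|\le3\delta e^\ell=e^{-\ell}$ on $[-\beta,\ell]$.\qed

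\medskip\noindent{\bf Proof of Lemma~\ref{lem:tail}.} We may assume that $\ip{A}{\Sigma}>0$. Then $\chi:=v^\top Av/\ip{A}{\Sigma}$ is distributed as a convex combination of squared standard Gaussians. By convexity, $\bbE e^{\chi/4}\le\sqrt2$. Since $x_+\le4e^{x/4-1}$ for all real $x$, we get $\bbE(\chi-K)_+\le(4\sqrt2/e)e^{-K/4}\le3e^{-K/4}$.\qed

\medskip\noindent{\bf Proof of Lemma~\ref{lem:rigid}.} Let $\theta_i\in[-2,2]$ be such that the semicircle density $\sqrt{4-x^2}/(2\pi)$ gives mass $i/n$ to $[\theta_i,2]$. The rigidity theorem~\cite[Theorem~2.2]{EYY} implies that, for any fixed $a>0$, we have $\max_i|\lambda_i(W)-\theta_i|\le n^{-2/3+a}$ with probability tending to one. Take $a=1/6$. For $0\le\delta\le4$, the mass of $[2-\delta,2]$ lies between $\delta^{3/2}/16$ and $\delta^{3/2}$. Hence $(i/n)^{2/3}\le2-\theta_i\le7(i/n)^{2/3}$.\qed

\medskip\noindent{\bf Proof of Lemma~\ref{lem:cond}.} This is the standard argument of~\cite{SER,BHSW}. The matrix $W$ is an isotropic Gaussian vector in $\bbS^n$ for the trace inner product, with variance $2/n$ in each direction. Put $\Pi_0:=I$. Suppose that, given the first $t-1$ answers, $\Pi_{t-1}W\Pi_{t-1}$ is isotropic Gaussian with this variance among the symmetric matrices supported on the range of $\Pi_{t-1}$. In the identity
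\[
\Pi_{t-1}W\Pi_{t-1}=\zeta_tv_tv_t^\top+(\xi_tv_t^\top+v_t\xi_t^\top)+\Pi_tW\Pi_t,
\]
the three terms are projections onto mutually orthogonal subspaces. They are therefore conditionally independent, with the stated laws. By the symmetry of $W$, the components of $Wv_t$ along $v_1,\ldots,v_{t-1}$ are already known. So the $t$-th answer reveals exactly $(\zeta_t,\xi_t)$, and the induction continues. Summing the identity over $t$ gives~\eqref{eq:decomp}.\qed

\end{document}
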